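\documentclass[12pt, leqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\nat}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}

\title[Equations with constant coefficients over function fields]{Polynomial equations with constant coefficients over function fields in positive characteristic}
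\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hilbert's 10th Problem, function field, additive polynomial, hermitian form, uniruled variety}
\subjclass{Primary: 12L05. Secondary: 03B25, 11R58, 11U05, 14G17.}

\begin{document}
\begin{abstract}
Let $F$ be a function field of positive characteristic with field of constants $K$, and let $R$ be a finitely generated subring of $F$.
We show that solvability over $F$ of polynomial equations with coefficients in $R$ is undecidable as soon as one such equation has a solution in $F$ but none in $K$.
This extends a theorem of Daans, in which $R$ has to contain a non-constant element.
In particular, Hilbert's Tenth Problem with integer coefficients is undecidable over every infinite finitely generated field of positive characteristic, and five unknowns suffice if the field contains a suitable finite field.
The proof also shows that uniruledness of fourfolds over $\overline{\ff_p}$ is undecidable.
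\end{abstract}
\maketitle

\section{Introduction}
Whether an algorithm can recognise the polynomial equations that are solvable over a field depends on the field, and also on the coefficients one allows.
For a field $F$ and a finitely generated ring $R$ with a morphism to $F$, write $\Th_\exists(F,R)$ for the set of polynomials over $R$, in any number of variables, which have a zero over $F$.
\emph{Hilbert's Tenth Problem over $F$ with coefficients in $R$} asks whether this set is decidable.
For example, $\Th_\exists(\rr(t),\zz)$ equals $\Th_\exists(\rr,\zz)$ and is decidable by Tarski's theorem, whereas Denef showed that $\Th_\exists(\rr(t),\zz[t])$ is undecidable \cite{Den78}.

This paper concerns \emph{function fields} $F/K$, that is, finitely generated transcendental field extensions, in characteristic $p>0$.
The basic result in this setting is the following.

\begin{thm}[Pheidas \cite{Phe91}, Videla \cite{Vid94}]\label{TI:PV}
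$\Th_\exists(\ff_p(t),\zz[t])$ is undecidable for every prime $p$.
\end{thm}

Eisentr\"ager and Shlapentokh \cite{ES17} extended this to all function fields not containing $\overline{\ff_p}$, with a ring of coefficients produced by their proof.
Daans then showed that any one non-constant coefficient is enough.

\begin{thm}[Daans {\cite[Theorem 1.4]{Daa25}}]\label{TI:Daans}
If $F/K$ is a function field of characteristic $p$ with $\overline{\ff_p}\not\subseteq K$, then $\Th_\exists(F,\zz[t])$ is undecidable for every $t\in F$ transcendental over $K$.
\end{thm}

Until recently, undecidability without such a coefficient was known only after adding a predicate for the non-constant elements \cite{Tyr19} or a universal quantifier \cite{AF24}.
For rational function fields this changed with the existential definitions of $\ff_q[t]$ in $\ff_q(t)$ found by Pasten and Vidaux \cite{PV26}, for $q\equiv 3 \bmod 4$, and by Fehm \cite{Feh26}.
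Fehm deduces that $\Th_\exists(\ff_q(t),\zz)$ is undecidable, and so is $\Th_\exists(K(t),\zz[t])$ for every field $K$ of characteristic $p$ \cite[Corollaries 1.2 and 1.6]{Feh26}.
All these results are instances of one question.

\begin{ques}\label{Q:main}
For which function fields $F/K$ of positive characteristic and which finitely generated subrings $R\subseteq F$ is $\Th_\exists(F,R)$ decidable?
\end{ques}

There is one trivial source of decidability: the problem over $F$ may be the same as the problem over $K$.
For instance, $\Th_\exists(K(t),R)=\Th_\exists(K,R)$ whenever $K$ is infinite and $R\subseteq K$, so that $\Th_\exists(\overline{\ff_p}(t),\zz)$ is decidable.
We answer Question~\ref{Q:main} by showing that there is no other source.

\begin{thm}[see Theorem~\ref{T:main}]\label{TI:main}
Let $F/K$ be a function field of characteristic $p>0$, with $K$ algebraically closed in $F$, and let $R$ be a finitely generated subring of $F$.
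Then $\Th_\exists(F,R)$ is decidable if and only if
\[ R\subseteq K,\quad \Th_\exists(F,R)=\Th_\exists(K,R),\quad\text{and}\quad \Th_\exists(K,R)\text{ is decidable.} \]
\end{thm}

The case $R\not\subseteq K$ is Theorem~\ref{TI:Daans} without the hypothesis on $K$.
Our main interest is the case in which all coefficients are constant.
If $K=\ff_q$, then $(X^q-X)Y-1$ has a zero over $F$ and none over $K$, which gives the following.

\begin{cor}\label{CI:fg}
$\Th_\exists(F,\zz)$ is undecidable for every infinite finitely generated field $F$ of positive characteristic.
\end{cor}

\begin{ex}
Let $K$ be any field of characteristic $p$, and let $F$ be the function field of a geometrically integral affine hypersurface over $K$ without $K$-points.
By Theorem~\ref{TI:main}, the coefficients of its equation already make the problem over $F$ undecidable.
For $p$ odd, one can take $K=\ff_p(\!(s)\!)$, the ring $R=\ff_p[s]$, and the conic $X^2-aY^2=s$ with $a\in\ff_p$ a non-square.
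\end{ex}

The method is economical in the number of unknowns, and it has a geometric consequence.

\begin{thm}[see Theorems~\ref{T:five} and~\ref{T:uniruled}]\label{TI:five}
Let $p$ be a prime.
\begin{enumerate}[(a)]
\item There is a power $q$ of $p$ such that, for every infinite finitely generated field $F\supseteq\ff_q$, no algorithm decides whether a polynomial in $\zz[X_1,\dots,X_5]$ has a zero in $F^5$.
\item No algorithm decides whether a smooth irreducible affine fourfold over $\overline{\ff_p}$ is uniruled.
\end{enumerate}
\end{thm}

We do not know whether five is the least possible number of unknowns.
For the other fields in Corollary~\ref{CI:fg} we only obtain a bound depending on $p$ (Remark~\ref{R:bound}).

The proofs in \cite{Phe91,Vid94,ES17,Daa25} interpret arithmetic through a valuation on $F$.
We define no valuation on $F$, and we do not use the main theorems of \cite{PV26,Feh26}.
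Instead, the role of the missing coefficient $t$ is played by the \emph{operator}
\[ z\colon x\mapsto x^p+x^{1/p}, \]
which is available without parameters.
It is self-adjoint for the product pairing modulo Artin--Schreier elements $w^p-w$.
A system of quadratic forms over $\ff_p[z]$ therefore gives a system of Artin--Schreier equations with coefficients in $\ff_p$.
Our main technical result, Theorem~\ref{T:transfer}, implies that these equations have a non-constant solution in $F$ precisely when the forms have a common non-trivial zero over $\ff_p(z)$.
This yields the following statement, from which Theorem~\ref{TI:main} follows by Theorem~\ref{TI:PV}.

\begin{thm}[see Theorem~\ref{T:formula}]
Let $F/K$ be a function field of characteristic $p>0$.
From a polynomial $f$ over $\ff_p[z]$ one can compute a parameter-free positive-existential formula which defines all of $F$ if $f$ has a zero over $\ff_p(z)$, and a set of elements algebraic over $K$ otherwise.
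\end{thm}

The equations are set up in Section~\ref{S:prelim}, and their solutions are analysed in Section~\ref{S:transfer}.
Section~\ref{S:reduction} converts Theorem~\ref{TI:PV} into a statement about quadratic forms.
Theorem~\ref{TI:main} is proved in Section~\ref{S:main} and Theorem~\ref{TI:five} in Section~\ref{S:five}.

\section{Preliminaries on additive polynomials}\label{S:prelim}
Fix a prime $p$ and a power $q=p^m$.
Only the case $q=p$, in which the rings $\Lambda$ and $\mc D$ below are commutative, is needed for Theorem~\ref{TI:main}.

Let $\Lambda$ be the ring of twisted Laurent polynomials $\sum_j c_j\tau^j$ with $c_j\in\ff_q$ and $\tau c=c^p\tau$.
The element $\pi=\tau^m$ is central.
Inverting the non-zero elements of $\ff_p[\pi]$ gives a division ring $\mc D$, of finite dimension over its centre $\ff_p(\pi)$.
For $0\ne\lambda\in\Lambda$ put $|\lambda|=p^j$, where $\tau^j$ is the highest power occurring in $\lambda$.
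This extends to an ultrametric absolute value on $\mc D$.

The rule $(c\tau^j)^*=\tau^{-j}c$ defines an involution of $\Lambda$ and of $\mc D$.
For a matrix or column vector $G$, we write $G^*$ for the conjugate transpose, and we call $G$ \emph{hermitian} if $G^*=G$.
An \emph{isotropic vector} of a finite set $\mc H\subseteq M_n(\mc D)$ is a non-zero $\ell\in\mc D^n$ with $\ell^*G\ell=0$ for all $G\in\mc H$.
Non-zero right multiples of an isotropic vector are isotropic.

Replacing each $G\in\mc H$ by the two matrices $G+G^*$ and $\pi G+\pi^{-1}G^*$ does not change the isotropic vectors, since $\pi^2\neq1$.
After first clearing central denominators, we may therefore always assume that $\mc H$ consists of hermitian matrices over $\Lambda$.

Let $\Omega$ be a perfect field containing $\ff_q$.
It is a left $\Lambda$-module via $\tau x=x^p$.
Put $\wp(w)=w^p-w$, and write $x\equiv y$ if $x-y\in\wp(\Omega)$.
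Since $x^p\equiv x$, we have
\begin{equation}\label{E:adjoint}
x\cdot(\lambda y)\equiv(\lambda^*x)\cdot y\qquad(x,y\in\Omega,\ \lambda\in\Lambda).
\end{equation}
This is the adjoint of an additive polynomial, which goes back to Ore; see \cite{Poo96}.
For $G\in M_n(\Lambda)$ and $\bx\in\Omega^n$ set
\[ G[\bx]=\sum_{a,b}x_a\cdot(G_{ab}x_b)\in\Omega. \]
By \eqref{E:adjoint}, for any matrix $U$ over $\Lambda$ with $n$ rows,
\begin{equation}\label{E:change}
G[\bx]\equiv G^*[\bx]\qquad\text{and}\qquad G[U\by]\equiv(U^*GU)[\by].
\end{equation}
If $\Omega$ is the perfect closure of $F$, then $F\cap\wp(\Omega)=\wp(F)$, because Artin--Schreier equations are separable.

Let $\mc H\subseteq M_n(\Lambda)$ be a finite set of hermitian matrices and let $J\geq1$.
For $H\in\mc H$ and $i\in\nat$, raising the expression $(\pi^iH)[\bx]$ to the $p$-th power sufficiently often gives a polynomial $P_{H,i}\in\ff_q[X_1,\dots,X_n]$ with $P_{H,i}(\bx)\equiv(\pi^iH)[\bx]$.
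We denote by $\mc X(\mc H,J)$ the affine scheme over $\ff_q$ given by
\begin{equation}\label{E:system}
w_{H,i}^p-w_{H,i}=P_{H,i}(x_1,\dots,x_n)\qquad(H\in\mc H,\ J\le i<J+n).
\end{equation}
It is a finite \'etale cover of $\mathbb A^n$.
For $n=1$, equations of this shape define the supersingular curves studied by van der Geer and van der Vlugt \cite{GV92}.

\begin{lem}\label{L:curve}
Let $\ell\in\Lambda^n$ be an isotropic vector of $\mc H$ in which no negative power of $\tau$ occurs.
Then $\mc X(\mc H,J)$ has a point over $\ff_q[T]$ with $\bx=\ell T$, and this $\bx$ is non-constant.
\end{lem}
\begin{proof}
The entries of $\ell T$ are additive polynomials in $T$, not all zero.
In the perfect closure of $\ff_q(T)$ we have $P_{H,i}(\ell T)\equiv(\pi^i\ell^*H\ell)[T]=0$, by \eqref{E:change} and because $\pi$ is central.
So \eqref{E:system} can be solved with $w_{H,i}\in\ff_q(T)$.
These elements are integral over $\ff_q[T]$, hence lie in $\ff_q[T]$.
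\end{proof}

\section{Artin--Schreier equations over function fields}\label{S:transfer}
The aim of this section is the following converse to Lemma~\ref{L:curve}.

\begin{thm}\label{T:transfer}
Let $K\supseteq\ff_q$ be algebraically closed, and let $F/K$ be a function field in one variable of genus at most $\mf g$.
Let $\mc H\subseteq M_n(\Lambda)$ be a finite set of hermitian matrices, and suppose that
\begin{equation}\label{E:J}
q^J>4n^2(3n+2\mf g+2).
\end{equation}
If $\mc X(\mc H,J)$ has an $F$-point with $\bx\notin K^n$, then $\mc H$ has an isotropic vector.
\end{thm}

Let $\Omega$ be the perfect closure of $F$.
Every place of $F/K$ extends uniquely to $\Omega$.
Thus $x\in\Omega^\times$ has a divisor of zeros $(x)_0$ and a divisor of poles $(x)_\infty$, with coefficients in $\zz[1/p]$ and of the same degree $h(x)$.
We put $(0)_\infty=0$ and $h(0)=0$.
At a pole of $x$, the highest power of $\tau$ dominates in $\lambda x$, so
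\begin{equation}\label{E:poles}
(\lambda x)_\infty=|\lambda|\,(x)_\infty\qquad(\lambda\in\Lambda).
\end{equation}

We first choose good coordinates.
The argument is a variant of basis reduction for lattices over a polynomial ring (see e.g.~\cite{Len85}).

\begin{lem}\label{L:reduced}
Let $\bx\in F^n\setminus K^n$.
There exist $U\in\GL_n(\Lambda)$, $\by\in F^n$ and $1\le k\le n$ such that $\bx=U\by$ and
\begin{enumerate}[(i)]
\item $y_a\in K$ for $a>k$, and the differentials $dy_1,\dots,dy_k$ are linearly independent over $\ff_q$;
\item $h(\lambda_1y_1+\dots+\lambda_ky_k)\geq\frac1n|\lambda_1|\max_a h(y_a)$ for all $\lambda_1,\dots,\lambda_k\in\Lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{E:poles}, the $\Lambda$-submodule of $\Omega/K$ generated by $x_1,\dots,x_n$ is torsion-free.
It thus embeds in its localisation $V$, a left $\mc D$-vector space of dimension at most $n$.
The function $h$ extends to $V$.
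There it is subadditive, positive on non-zero vectors, and satisfies $h(\lambda v)=|\lambda|h(v)$.
Define
\[ \|v\|=\inf\big\{\max_j h(v_j) \;\big|\; v=v_1+\dots+v_s,\ s\geq 1,\ v_j\in V\big\}. \]
Then $\|v+v'\|\le\max\{\|v\|,\|v'\|\}$ and $\|\lambda v\|=|\lambda|\,\|v\|$.
If $s>n$, then after renumbering there is a relation $\sum_j c_jv_j=0$ with $c_s=1$ and all $|c_j|\le1$.
So $v=\sum_{j<s}(1-c_j)v_j$ is a shorter decomposition whose maximum is no larger.
We may therefore restrict to $s\le n$, and obtain
\begin{equation}\label{E:norm}
\tfrac1n h(v)\le\|v\|\le h(v).
\end{equation}

Non-zero vectors whose norms lie in distinct cosets of $p^\zz$ are linearly independent, so at most $n$ cosets occur.
Classes of elements of $F\setminus K$ have norm at least $1/n$.
Hence there is $\by\in F^n\cap\GL_n(\Lambda)\bx$ for which $\sum_a\|y_a\|$ is minimal.
Order its entries so that $\|y_1\|\geq\dots\geq\|y_n\|$, and let $y_1,\dots,y_k$ be the non-constant ones.
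Note that $k\geq1$.

Suppose that $\sum_{a\le k}c_a\,dy_a=0$ with $c_a\in\ff_q$ not all zero, and let $b$ be the least index with $c_b\ne0$.
Then $\tau^{-1}\sum_a c_ay_a$ lies in $F$ and has norm at most $\|y_b\|/p$.
Substituting it for $y_b$ contradicts minimality.
This proves (i).

Next we claim that $\|\sum_a\lambda_ay_a\|$ equals $\mu=\max_a|\lambda_a|\,\|y_a\|$.
Suppose it is smaller.
Let $I$ be the set of indices attaining $\mu$, and for $a\in I$ let $c_a\tau^{j_a}$ be the highest term of $\lambda_a$.
Then $\|\sum_{a\in I}c_a\tau^{j_a}y_a\|<\mu$ as well.
Choose $b\in I$ with $j_b$ minimal.
The element $\tau^{-j_b}\sum_{a\in I}c_a\tau^{j_a}y_a$ lies in $F$ and has norm less than $\|y_b\|$.
Substituting it for $y_b$ again contradicts minimality.
The claim follows, and with \eqref{E:norm} it gives
\[ h\Big(\sum_a\lambda_ay_a\Big)\geq|\lambda_1|\,\|y_1\|=|\lambda_1|\max_a\|y_a\|\geq\tfrac1n|\lambda_1|\max_ah(y_a).\qedhere \]
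\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:transfer}]
Take $U$, $\by$ and $k$ as in Lemma~\ref{L:reduced}.
We show that the first column of $U$ is isotropic.
Fix $H\in\mc H$ and put $G=U^*HU$, so that we have to prove $G_{11}=0$.
By \eqref{E:change} and \eqref{E:system},
\begin{equation}\label{E:vanish}
(\pi^iG)[\by]\equiv0\qquad(J\le i<J+n).
\end{equation}

From now on, $a$ and $b$ range over $1,\dots,k$.
Put
\[ \zeta_a=\sum_bG_{ab}y_b\in\Omega,\qquad Z=\sup_a(\zeta_a)_\infty,\qquad D=\sup_a(y_a)_\infty, \]
and let $\delta=\max_ah(y_a)\geq1$.
Suppose that $G_{11}\neq0$.
Since $G_{11}^*=G_{11}$, we have $|G_{11}|\geq1$, so Lemma~\ref{L:reduced}(ii) gives
\begin{equation}\label{E:lower}
\deg Z\geq h(\zeta_1)\geq\delta/n.
\end{equation}
We will contradict this by differentiating \eqref{E:vanish}.

For $x\in F$ write $x'=dx/dy_1$.
Let $B$ be the divisor of zeros of $dy_1$, and put $D_1=3D+B$.
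As $\deg B\le2\mf g-2+2\delta$, we have
\begin{equation}\label{E:D1}
\deg D_1\le(3n+2\mf g+2)\delta.
\end{equation}
The poles of any $x\in K[y_1,\dots,y_k]$ lie in the support of $D$, whence
\begin{equation}\label{E:derivative}
(x')_\infty\le(x)_\infty+D+B.
\end{equation}
The same holds for every $x\in F$ integral over $K[y_1,\dots,y_k]$.

Fix $i$ with $J\le i<J+k$.
For $\lambda\in\Lambda$, let $\lambda_+$ be the sum of its terms with a positive power of $\tau$.
We rewrite $(\pi^iG)[\by]$ by means of \eqref{E:adjoint}.
A term involving a constant entry of $\by$ is congruent to a constant or to a constant multiple of some $y_a$.
In each remaining term with a negative power of $\tau$, we move the operator to the other factor.
Since $(\pi^iG)^*=\pi^{-i}G$, the result is that $(\pi^iG)[\by]$ is congruent to
\[ \Phi=\sum_ay_az_a+Q,\qquad z_a=\sum_b\big((\pi^i+\pi^{-i})G_{ab}\big)_+\,y_b, \]
where $Q$ is a polynomial of degree at most $2$ in $y_1,\dots,y_k$ over $K$.
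Each $z_a$ is a $p$-th power in $F$, so $z_a'=0$.
Moreover, $z_a$ differs from $\zeta_a^{q^i}+\zeta_a^{q^{-i}}$ by a sum of terms $c\tau^jy_b$ with $j\le0$.
Therefore
\[ z_a=\zeta_a^{q^i}+\varepsilon_a\qquad\text{with}\quad(\varepsilon_a)_\infty\le\tfrac{q^i}{p}Z+D, \]
and $(\Phi)_\infty\le q^iZ+2D$.

By \eqref{E:vanish} there is $w\in F$ with $w^p-w=\Phi$.
It satisfies $(w)_\infty=\frac1p(\Phi)_\infty\le\frac{q^i}{p}Z+D$.
Differentiating $w^p-w=\Phi$, we find
\[ \sum_a\zeta_a^{q^i}y_a'=-w'-Q'-\sum_a\varepsilon_ay_a'. \]
By \eqref{E:derivative}, the divisor of poles of the right-hand side is at most $\frac{q^i}{p}Z+D_1$.
Taking $q^i$-th roots, we conclude that
\begin{equation}\label{E:linear}
\Big(\sum_a(y_a')^{q^{-i}}\zeta_a\Big)_\infty\le\tfrac1pZ+q^{-J}D_1\qquad(J\le i<J+k).
\end{equation}

Let $\Delta$ be the determinant of the $k\times k$ matrix with entries $(y_a')^{q^{-i}}$.
Up to sign and a power of Frobenius, it is the Moore determinant of $y_1',\dots,y_k'$.
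These elements are linearly independent over $\ff_q$, so $\Delta\ne0$.
Each entry of the matrix has divisor of poles at most $q^{-J}D_1$.
Hence $\deg(\Delta)_0=\deg(\Delta)_\infty\le nq^{-J}\deg D_1$, and Cramer's rule applied to \eqref{E:linear} gives
\[ Z\le\tfrac1pZ+nq^{-J}D_1+(\Delta)_0. \]
Taking degrees and using \eqref{E:lower} and \eqref{E:D1}, we obtain
\[ \frac{\delta}{2n}\le\Big(1-\frac1p\Big)\deg Z\le2nq^{-J}(3n+2\mf g+2)\delta. \]
This contradicts \eqref{E:J}.
\end{proof}

The next observation lets us apply Theorem~\ref{T:transfer} to arbitrary function fields.

\begin{lem}\label{L:onevariable}
Let $F/K$ be any function field.
There are finitely many function fields in one variable $F_j/K_j$, with $K_j$ algebraically closed and $F\subseteq F_j$, such that every element of $F$ transcendental over $K$ lies outside some $K_j$.
\end{lem}
\begin{proof}
Let $t_1,\dots,t_d$ be a transcendence basis of $F/K$.
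Inside an algebraic closure of $F$, let $K_j$ be the algebraic closure of $K(t_i\mid i\ne j)$, and put $F_j=FK_j$.
An element transcendental over $K$ can be exchanged for some $t_j$ in the basis, and then it does not lie in $K_j$.
\end{proof}

\section{A reduction to quadratic forms}\label{S:reduction}
Theorem~\ref{T:transfer} produces points of projective space.
We thus need a version of Theorem~\ref{TI:PV} in which there are no unwanted solutions at infinity.
We also want the solutions, when they exist, to be polynomials.
Both are achieved with quaternions, whose reduced traces were used to define integrality in \cite{Eis05,Poo09}.

Let $z$ be a variable, put $e=z(z-1)$, and let $\mc O\subseteq\ff_p(z)$ be the ring of functions regular at $0$ and $1$.
Fix the quaternion algebra $\mc A$ over $\ff_p(z)$ which is ramified exactly at these two places, and a maximal $\ff_p[z]$-order $\mc M\subseteq\mc A$.

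\begin{lem}\label{L:quaternion}
If $\kappa\in\mc A$ and $\Nrd(\kappa)=e$, then $\Trd(\kappa)\in e\mc O$.
Conversely, for every $u\in\ff_p[z]$ there is $\kappa\in\mc M$ with $\Nrd(\kappa)=e$ and $\Trd(\kappa)=eu$.
\end{lem}
\begin{proof}
Let $v$ be the normalised valuation at $0$ or at $1$.
Then $\frac12v\circ\Nrd$ is a valuation on $\mc A$ extending $v$.
Both $\kappa$ and its conjugate have value $\frac12$, so $v(\Trd(\kappa))>0$.

For the converse, note that $T^2-euT+e$ is an Eisenstein polynomial at both ramified places.
The quadratic field it defines therefore splits $\mc A$, so the polynomial has a root $\kappa\in\mc A$.
Being integral, $\kappa$ lies in some maximal order.
As $\mc A$ is unramified at infinity, Eichler's theorem \cite[Theorem 34.9]{Rei75} applies: a one-sided ideal of a maximal order is principal if its reduced norm is principal.
Since $\ff_p[z]$ is a principal ideal domain, all maximal orders are conjugate.
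So a conjugate of $\kappa$ lies in $\mc M$.
\end{proof}

\begin{prop}\label{P:quadrics}
From $f\in\ff_p[z][X_1,\dots,X_k]$ one can compute quadratic forms $Q_1,\dots,Q_s\in\ff_p[z][Y_1,\dots,Y_n]$ such that the following are equivalent:
\begin{enumerate}[(a)]
\item $f$ has a zero in $\ff_p(z)^k$;
\item $Q_1,\dots,Q_s$ have a common zero in $\{1\}\times\ff_p[z]^{n-1}$;
\item $Q_1,\dots,Q_s$ have a common zero in $\ff_p(z)^n\setminus\{0\}$.
\end{enumerate}
The numbers $n$ and $s$ are bounded in terms of $k$ and the degree of $f$ in $X_1,\dots,X_k$.
\end{prop}
\begin{proof}
Let $f^h(X_0,\dots,X_k)$ be the homogenisation of $f$.
We express $X_0\neq0$ by a standard device and consider the system
\[ f^h(X_0,\dots,X_k)=0,\qquad X_0U=(zV-1)\big((z-1)V-1\big). \]
If it has a solution in $\mc O$, then $V$ is neither $1/z$ nor $1/(z-1)$.
So $X_0\ne0$, and (a) holds.
If (a) holds, then the system has a solution in $\ff_p[z]$.
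Indeed, clear denominators, write $X_0=z^jb$ with $z\nmid b$, and choose $V$ such that $z^j$ divides $(z-1)V-1$ and $b$ divides $zV-1$.
By introducing new unknowns for monomials, we obtain a system of degree at most $2$, in unknowns $u_1,\dots,u_l$, with the same two properties.

Now substitute $u_j=\Trd(\kappa_j)/e$, clear denominators, and add the equations $\Nrd(\kappa_j)=e$.
Write each $\kappa_j$ in coordinates with respect to an $\ff_p[z]$-basis of $\mc M$.
Homogenise all equations to degree $2$ with a new variable $Y_1$, and call the resulting forms $Q_1,\dots,Q_s$.

By Lemma~\ref{L:quaternion}, (a) implies (b), and clearly (b) implies (c).
At a common zero with $Y_1=0$ we have $\Nrd(\kappa_j)=0$ for all $j$, so all $\kappa_j$ vanish.
A non-trivial common zero can therefore be scaled so that $Y_1=1$.
Then all $u_j$ lie in $\mc O$ by Lemma~\ref{L:quaternion}, and (a) follows.
\end{proof}

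\section{Proof of the main theorem}\label{S:main}
\begin{thm}\label{T:formula}
Let $F/K$ be a function field of characteristic $p>0$.
From a polynomial $f$ over $\ff_p[z]$ one can compute a formula $\varphi_f(x)$, asserting the solvability of a system of equations with integer coefficients, with the following properties.
\begin{enumerate}[(i)]
\item If $f$ has a zero over $\ff_p(z)$, then $F\models\varphi_f(t)$ for all $t\in F$.
\item If $F\models\varphi_f(t)$ for some $t\in F$ transcendental over $K$, then $f$ has a zero over $\ff_p(z)$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $q=p$, so that $\mc D=\ff_p(\tau)$, and identify $z$ with $\tau+\tau^{-1}$.
The fixed field of $*$ is then $\ff_p(z)$.
For each form $\sum_{a\le b}c_{ab}Y_aY_b$ provided by Proposition~\ref{P:quadrics}, consider the equation $\sum_{a\le b}Y_a^*c_{ab}Y_b=0$.
Add the equations $Y_a^*Y_b-Y_b^*Y_a=0$ for all $a,b$.
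If a non-zero solution in $\mc D^n$ is scaled so that one coordinate is $1$, then the added equations put all its coordinates in $\ff_p(z)$.
As explained in Section~\ref{S:prelim}, we thus obtain a finite set $\mc H\subseteq M_n(\Lambda)$ of hermitian matrices whose isotropic vectors are, up to scaling, the non-trivial common zeros of $Q_1,\dots,Q_s$ over $\ff_p(z)$.

Let $\mf g$ be the largest genus of the fields $F_j/K_j$ in Lemma~\ref{L:onevariable}, and choose $J$ satisfying \eqref{E:J}.
Let $\varphi_f(x)$ state that there are a solution of \eqref{E:system} and an element $w$ with
\begin{equation}\label{E:link}
w^p-w=x_1^{1+p^J}-x^{1+p^J}.
\end{equation}

Suppose that $f$ has a zero over $\ff_p(z)$.
Then $\mc H$ has an isotropic vector $\ell\in\Lambda^n$ with $\ell_1=1$.
Apply Lemma~\ref{L:curve} to $\ell\tau^N$ for large $N$, and substitute any $t\in F$ for $T$.
This gives a solution of \eqref{E:system} with $x_1=t^{p^N}$.
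Equation \eqref{E:link} then holds for $x=t$ and $w=\sum_{0\le j<N}t^{(1+p^J)p^j}$.
This proves (i).

Suppose that $F\models\varphi_f(t)$ with $t$ transcendental over $K$, and choose $j$ with $t\notin K_j$.
If $x_1$ were in $K_j$, then \eqref{E:link} would give $t^{1+p^J}\in\wp(F_j)$.
This contradicts Theorem~\ref{T:transfer} for the $1\times1$ matrix $(1)$, which has no isotropic vector.
Hence $\bx\notin K_j^n$.
By Theorem~\ref{T:transfer}, $\mc H$ has an isotropic vector, and Proposition~\ref{P:quadrics} gives (ii).
\end{proof}

\begin{thm}\label{T:main}
Let $F/K$ be a function field of characteristic $p>0$, with $K$ algebraically closed in $F$, and let $R\subseteq F$ be a finitely generated subring.
Suppose that some $g\in R[T_1,\dots,T_l]$ has a zero in $F^l$ but none in $K^l$.
Then $\Th_\exists(F,R)$ is undecidable.
\end{thm}
\begin{proof}
By Theorem~\ref{T:formula}, a polynomial $f$ over $\ff_p[z]$ has a zero over $\ff_p(z)$ if and only if
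\[ F\models\exists t_1,\dots,t_l\,\big(g(t_1,\dots,t_l)=0\wedge\varphi_f(t_1)\wedge\dots\wedge\varphi_f(t_l)\big). \]
By Theorem~\ref{TI:PV}, solvability in $F$ of systems of equations over $R$ is therefore undecidable.

It remains to pass from systems to single equations.
Suppose that every non-constant polynomial in $R[T]$ has a root in $F$.
Then $F$ contains an algebraic closure of the fraction field of $R$ \cite{Gil68}.
Every algebraically closed subfield of $F$ lies in $K$, so $g$ has a zero in $K^l$, contrary to our assumption.
Hence some non-constant polynomial in $R[T]$ has no root in $F$.
Its homogenisation vanishes on $F^2$ only at $(0,0)$, and so combines any two equations into one.
\end{proof}

Theorem~\ref{TI:main} follows.
If $R$ contains an element $t\notin K$, take $g=T_1-t$.
If $R\subseteq K$, then a polynomial $g$ as above exists precisely when $\Th_\exists(F,R)\ne\Th_\exists(K,R)$.

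\section{Equations in five unknowns}\label{S:five}
The proofs of Theorem~\ref{TI:PV} give an existential interpretation of $(\nat,+,\cdot)$ in $\ff_p(t)$ in which $t^e$ represents $e$; see also \cite[Lemma 4.1]{PV26}.
Together with Matiyasevich's theorem \cite{Mat70}, this provides one polynomial $f\in\ff_p[t][Y,X_1,\dots,X_k]$ for which the set
\[ A=\{e\in\nat\mid f(t^e,X_1,\dots,X_k)\text{ has a zero in }\ff_p(t)^k\} \]
is undecidable.

\begin{rem}\label{R:bound}
In the proof of Theorem~\ref{T:formula}, the field $F$ only influences the exponent $J$.
Using the polynomials $f(t^e,X_1,\dots,X_k)$, we see that Corollary~\ref{CI:fg} holds for equations in a number of unknowns that depends only on $p$.
\end{rem}

To make this number small, we use the non-commutativity of $\mc D$ for $q\neq p$.

\begin{prop}\label{P:four}
There is a power $q$ of $p$ for which no algorithm decides whether a finite subset of $M_4(\mc D)$ has an isotropic vector.
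\end{prop}
\begin{proof}
We reduce membership in $A$ to this problem.
One coordinate will store all the unknowns, a second will check the equations, and a third will exclude solutions at infinity.

\emph{Step 1: storing the unknowns.}
Apply Proposition~\ref{P:quadrics} to $f(t^e,X_1,\dots,X_k)$ and set $Y_1=1$.
We obtain $s$ equations over $\ff_p[t]$ of degree at most $2$, not all linear, in unknowns $y_1,\dots,y_l$.
They have a solution in $\ff_p[t]$ if $e\in A$, and no solution in $\ff_p(t)$ otherwise.
We may take $s$ and $l$ independent of $e$.

Fix $N>2p^{2l+1}$, put $r=p^N$, and write $\ff_r=\ff_p(\theta)$ and $\theta_i=\theta^{p^{2i}}$.
The $l^2$ products $\theta_i\theta_j^p$ with $1\le i,j\le l$ are distinct powers of $\theta$ with exponent less than $N$.
They are therefore linearly independent over $\ff_p$, and so are the $\theta_i$.
Let $\sigma$ act on $\ff_r(t)$ by raising constants to the $p$-th power, and let $\Tr$ be the trace to $\ff_p(t)$.
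If $\eta=\sum_iy_i\theta_i$ with $y_i\in\ff_p(t)$, then $\eta\,\sigma(\eta)=\sum_{i,j}y_iy_j\theta_i\theta_j^p$.
Since the trace form is non-degenerate, our $s$ equations, together with the $N-l$ linear conditions for $\eta\in\ff_r(t)$ to have this shape, can be written as
\begin{equation}\label{E:trace}
\Tr\big(a_j+b_j\eta+c_j\eta\,\sigma(\eta)\big)=0\qquad(0\le j<M).
\end{equation}
Here $M=N-l+s$, the coefficients $a_j,b_j,c_j\in\ff_r[t]$ are computable from $e$, and some $c_j$ is non-zero.

\emph{Step 2: checking the equations.}
Take $q=p^m$ with $m=2MN$.
In $\mc D$ put
\[ z=\pi+\pi^{-1},\qquad u=\tau^{2N}+\tau^{-2N}. \]
Choose $z_0\in\ff_p\setminus\{2,-2\}$ and identify $t$ with $(z-z_0)^{-1}$.
The fields $E_1=\ff_r(t)$ and $E=\ff_r(u)$ are the sets of $*$-fixed elements of the subfields $\ff_r(\pi)$ and $\ff_r(\tau^{2N})$ of $\mc D$.
The elements $1,u,\dots,u^{M-1}$ form a basis of $E$ over $E_1$.
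The map $x\mapsto\tau x\tau^{-1}$ extends $\sigma$ to $E$ and fixes $u$.

Put $a=\sum_ja_ju^j$, and define $b$ and $c\ne0$ in the same way.
By the additive form of Hilbert's Theorem 90, an element $\eta\in E_1$ satisfies \eqref{E:trace} if and only if there is $\xi\in E$ with
\begin{equation}\label{E:H90}
\sigma(\xi)-\xi=a+b\eta+c\eta\,\sigma(\eta).
\end{equation}
If moreover $\eta\in\ff_r[t]$, then $\xi$ can be taken in $W=\sum_{j<M}\ff_r[t]u^j$.

By the double centraliser theorem, $\ff_r(\pi)$ and $\ff_r(\tau^{2N})$ are the centralisers of finite sets $\Gamma_1,\Gamma\subseteq\mc D$, both of which we take to contain $1$.
For $\eta,\xi\in\mc D$, the equations
\begin{equation}\label{E:first}
\begin{gathered}
\gamma\eta=\eta^*\gamma\quad(\gamma\in\Gamma_1),\qquad\gamma\xi=\xi^*\gamma\quad(\gamma\in\Gamma),\\
\tau\xi-\xi^*\tau=a\tau+\eta^*b\tau+\eta^*c\tau\eta
\end{gathered}
\end{equation}
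thus say exactly that $\eta\in E_1$, that $\xi\in E$, and that \eqref{E:H90} holds.

\emph{Step 3: an auxiliary quadratic equation.}
Let $\alpha\mapsto\bar\alpha$ be the non-trivial automorphism of $\ff_{r^2}(u)/E$; it is induced by conjugation with $\tau^N$.
For $\alpha,\beta\in\ff_{r^2}(u)$, the element $\kappa=\alpha+\beta\tau^N+\tau^{-N}\beta$ is fixed by $*$ and commutes with $E$.
A direct computation shows that $\kappa^2-\lambda\kappa+\mu=0$, where
\begin{equation}\label{E:quadric}
\lambda=\alpha+\bar\alpha,\qquad\mu=\alpha\bar\alpha-(\beta^2+u\beta\bar\beta+\bar\beta^2).
\end{equation}
For given $\lambda,\mu\in E$, these equations in $\alpha,\beta$ define an affine quadric surface over $E$.
Over an algebraic closure, its projective closure is given by an orthogonal sum of two binary forms, with discriminants $\lambda^2-4\mu$ and $u^2-4$.
It is therefore smooth when $\lambda^2\ne4\mu$.

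Let $S$ be the set of places $u=\infty,2,-2$ of $E$.
At every other place the conic at infinity has smooth reduction, and hence a local point.
Fix $\alpha_0\in\ff_{r^2}\setminus\ff_r$, and put $\lambda_0=\alpha_0+\bar\alpha_0$ and $\mu_0=\alpha_0\bar\alpha_0$.
For $(\lambda,\mu)=(\lambda_0,\mu_0)$ the quadric is smooth and contains $(\alpha_0,0)$.
So if $(\lambda,\mu)$ is close enough to $(\lambda_0,\mu_0)$ at the places in $S$, the projective quadric is smooth and has points everywhere locally.
By the Hasse principle it then has an $E$-point.
(This holds in every characteristic, since a smooth quadric surface is the Weil restriction of a conic along a quadratic \'etale algebra.)
Its $E$-points are then Zariski dense, so \eqref{E:quadric} is solvable.

At the places in $S$, the function $z$ takes the values $\infty$ and $\pm2$.
Hence $t$ is regular there, and $W$ is bounded there.
We can thus fix $\epsilon\in\ff_p(t)^\times$, independent of $e$ and so small at $S$, that the above applies to $(\lambda,\mu)=(\lambda_0+\epsilon\xi,\ \mu_0+t\epsilon^2\xi^2)$ for every $\xi\in W$.
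It follows that for every $\xi\in W$ there is $\kappa\in\mc D$ with
\begin{equation}\label{E:second}
\xi^*\kappa=\kappa^*\xi,\qquad\kappa^*\kappa-\lambda_0\kappa-\epsilon\xi^*\kappa+\mu_0+t\epsilon^2\xi^*\xi=0.
\end{equation}

\emph{Step 4: conclusion.}
Homogenise \eqref{E:first} and \eqref{E:second} with a fourth unknown $\nu$, by putting $\nu^*$ on the left of each term without a starred unknown and $\nu$ on the right of each term without an unstarred one.
Each equation then has the form $\ell^*G\ell=0$, where $\ell$ is the column $(\nu,\eta,\xi,\kappa)$ and $G\in M_4(\mc D)$ is computable from $e$.
A solution with $\nu\ne0$ can be scaled so that $\nu=1$.
By Steps 1--3, such a solution exists if and only if $e\in A$.

It remains to exclude non-zero solutions with $\nu=0$.
For such a solution, \eqref{E:first} gives $\eta^*c\tau\eta=0$, so $\eta=0$.
If $\xi=0$, then \eqref{E:second} gives $\kappa^*\kappa=0$, so $\kappa=0$ too.
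Otherwise we scale so that $\xi=\epsilon^{-1}$, and \eqref{E:second} becomes
\[ \kappa=\kappa^*,\qquad\kappa^2-\kappa+t=0. \]
The function $t=\pi/(\pi^2-z_0\pi+1)$ has simple poles, so $T^2-T+t$ is irreducible over the centre $\ff_p(\pi)$.
By the Skolem--Noether theorem, its roots $\kappa$ and $1-\kappa$ are conjugate in $\mc D$.
Hence $|\kappa|=|1-\kappa|\geq1$.
This contradicts $|\kappa|\,|1-\kappa|=|t|<1$.
\end{proof}

\begin{thm}\label{T:five}
Let $q$ be as in Proposition~\ref{P:four}, and let $F\supseteq\ff_q$ be an infinite finitely generated field.
No algorithm decides whether a polynomial in $\zz[X_1,\dots,X_5]$ has a zero in $F^5$.
\end{thm}
\begin{proof}
Let $K$ be the finite field of constants of $F$, and let $\mf g$ bound the genera in Lemma~\ref{L:onevariable}.
Choose $J$ satisfying \eqref{E:J} for $n=4$.
Given a finite set $\mc H\subseteq M_4(\Lambda)$ of hermitian matrices, regard $\mc X(\mc H,J)$ as a scheme over $\ff_p$.
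Let $\mc Y$ be the complement of the finitely many closed points whose residue field embeds in $K$.
By Lemma~\ref{L:curve} and Theorem~\ref{T:transfer}, which hold for any embedding of $\ff_q$, we have $\mc Y(F)\ne\emptyset$ if and only if $\mc H$ has an isotropic vector.

We now pass to a single equation in the usual way; compare \cite{DDF}.
Let $V$ be an integral variety over $\ff_p$ of dimension $d\le4$.
Its function field is $\ff_p(T_1,\dots,T_d,\theta)$ for some $\theta\ne0$ integral over the polynomial ring $B=\ff_p[T_1,\dots,T_d]$.
For a suitable $0\ne g\in B$, the ring $B[\theta,1/g]$ contains $1/\theta$ and is the coordinate ring of a dense open subset of $V$.
As $\theta\in B[1/\theta]$, this ring equals $B[1/(g\theta)]$.
So the open subset is isomorphic to a closed hypersurface in $\mathbb A^{d+1}$.

By noetherian induction, $\mc Y$ is a finite union of locally closed subschemes of this kind, and their equations can be computed by elimination theory.
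The product of these equations has a zero in $F^5$ if and only if $\mc Y(F)\neq\emptyset$.
Proposition~\ref{P:four} completes the proof.
\end{proof}

\begin{thm}\label{T:uniruled}
No algorithm decides whether a smooth irreducible affine fourfold over $\overline{\ff_p}$ is uniruled.
\end{thm}
\begin{proof}
Take $q$ as in Proposition~\ref{P:four}, and $J$ satisfying \eqref{E:J} for $n=4$ and $\mf g=0$.
Given a finite set $\mc H\subseteq M_4(\Lambda)$ of hermitian matrices, compute an irreducible component $V$ of $\mc X=\mc X(\mc H,J)$ over $\overline{\ff_p}$.
It is smooth of dimension $4$.
If $V$ is uniruled, then it has a non-constant point over $\overline{\ff_p}(T)$, so $\mc H$ has an isotropic vector by Theorem~\ref{T:transfer}.

Conversely, let $\ell$ be an isotropic vector as in Lemma~\ref{L:curve}.
Let $K\supseteq\overline{\ff_p}$ be an uncountable algebraically closed field, let $\mathbf c\in K^4$, and put $\bx=\mathbf c+\ell T$.
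By \eqref{E:adjoint} and \eqref{E:change}, each $P_{H,i}(\bx)$ is congruent to $\alpha_{H,i}T$ for some $\alpha_{H,i}\in K$.
If $\alpha_{H,i}\neq0$, the substitution $T\mapsto\alpha_{H,i}^{-1}(T^p-T)$ makes this class zero.
It keeps zero classes zero, and the other classes remain constant multiples of $T$.
After finitely many substitutions we obtain a non-constant morphism $\mathbb A^1_K\to\mc X_K$ sending $0$ to a point above $\mathbf c$.
Adding elements of $\ff_p$ to the $w_{H,i}$, we reach every point above $\mathbf c$.
Thus a rational curve passes through every $K$-point of $V$, and $V$ is uniruled \cite[Section IV.1]{Kol96}.
The result now follows from Proposition~\ref{P:four}.
\end{proof}

\end{document}
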